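# Velocity averaging and the optimal regularity for equations driven by regular fractional noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to the endpoint, the Hölder exponent needed for pathwise uniqueness of $dX=b(t,X)\,dt+\sigma(X)\,dB$, where $\sigma$ is invertible and $B$ is a fractional Brownian motion with Hurst parameter $H>1$. For additive noise, shifted stochastic sewing gives the condition $\gamma>1-\frac1{2H}$. We prove that $\gamma>\max\{\frac12,1-\frac1H\}$ suffices, for the drift and for the diffusion coefficient, and that this exponent is optimal. Thus the threshold is constant for $1<H\le2$, and for $H\ge2$ strong well-posedness holds in the whole scaling-subcritical range. The gain comes from averaging over the velocity of the solution, which conditional estimates at small scales do not detect. As an application, we lower the exponent $\frac23$ to $\frac12$ for a class of degenerate Brownian equations that includes the Langevin equation.

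## 1 Introduction and the main theorem

An ordinary differential equation with Hölder coefficients can have many solutions, and a random perturbation can single out one of them. A basic model is

$$
dX_t=b(t,X_t)\,dt+\sigma(X_t)\,dB_t,\qquad X_0=x\in\mathbb R^d,\quad t\in[0,1], \tag{1.1}
$$

where $B$ is a fractional Brownian motion with Hurst parameter $H$ and the coefficients are $\gamma$-Hölder in space. The central question is how small $\gamma$ can be.

For $\sigma=I$ and $H<1$, Catellier and Gubinelli [2] proved uniqueness under the condition

$$
\gamma>1-\frac1{2H}. \tag{1.2}
$$

Gerencsér [11] showed that the same condition works for $H>1$, where the noise is differentiable. His proof introduced a shift into Lê's stochastic sewing lemma [16]. Galeati and Gerencsér [10] extended the theory to time-dependent drifts.

Matsuda and Perkowski [18] generalized the shifted lemma and used it to relax the regularity of the diffusion coefficient for $\frac12<H<1$. They asked for the optimal regularity. Matsuda and Mayorcas [17] reached $\gamma>\frac1{2H}$ in that range, and they expected their tools to give (1.2) for $H>1$.

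Recently, Hess-Childs and Rowan [15] proved that (1.2) is sharp for time-dependent drifts when $\frac12<H<1$. For $C^1$ drivers their examples stop at $\gamma=\frac12$. Scaling gives a second obstruction at $\gamma=1-\frac1H$, see [5, 10]. For $H>1$ this leaves the interval from $\max\{\frac12,1-\frac1H\}$ to $1-\frac1{2H}$. We close that gap.

To see where (1.2) comes from, let $g$ be a bounded function that oscillates at frequency $\lambda$. The noise accumulated over a time $L=\lambda^{-1/H}$ averages out these oscillations. Hence $\int_0^1g(X_t)\,dt$ behaves like a sum of $1/L$ orthogonal terms. Bounding each of them by $L$ gives the size $\lambda^{-1/(2H)}$. Uniqueness requires this to compensate the size $\lambda^{1-\gamma}$ of $\nabla b$ at frequency $\lambda$, which is (1.2).

The exponents in the sewing lemma itself cannot be improved [18, Remark 1.2]. However, for $H>1$ the bound on each term is wasteful. During a time $L$ the solution crosses about $\lambda L\gg1$ oscillations of $g$. There need be no cancellation if the velocity is known, as it essentially is after conditioning on the recent past. Without conditioning, the velocity at time $t$ is spread over a ball of radius $t^{H-1}$. Each term then has variance of order $L\lambda^{-1}t^{1-H}$, which suggests

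$$
\mathbb E\Big|\int_0^1g(X_t)\,dt\Big|^2\lesssim L^2+\frac1\lambda\int_L^1t^{1-H}\,dt\approx\lambda^{-\min\{1,\,2/H\}}.
$$

We now fix the setting. Let $W$ be a $d$-dimensional Brownian motion for a filtration $(\mathcal F_t)$. Let $f$ be an $\mathcal F_0$-measurable element of $C^1([0,1],\mathbb R^d)$, and for $H>1$ set

$$
B_t=f_t+\int_0^t(t-r)^{H-\frac12}\,dW_r . \tag{1.3}
$$

Up to a constant factor, this includes the two *standard models*. One is the Riemann–Liouville process, with $f=0$. The other, used in [10, 11] for non-integer $H$, is the $\lfloor H\rfloor$-fold integral of a Mandelbrot–van Ness fractional Brownian motion.

The paths of $B$ are $C^1$, so (1.1) is an ordinary integral equation. A *solution* is an $(\mathcal F_t)$-adapted process that satisfies it. *Pathwise uniqueness* means that, on every such filtered space, any two solutions with the same initial point agree almost surely.

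**Theorem 1.1.** *Let $H>1$ and*

$$
\max\Big\{\frac12,\,1-\frac1H\Big\}<\gamma<1. \tag{1.4}
$$

*Let $b$ be Borel with $\sup_t\|b(t,\cdot)\|_{C^\gamma}<\infty$. Let $\sigma\in C^\gamma(\mathbb R^d,\mathbb R^{d\times d})$ be invertible with bounded inverse. Then, for every $x\in\mathbb R^d$, pathwise uniqueness holds for (1.1), and there is a solution adapted to the completed filtration of $B$.*

*Moreover, suppose that $b_k,\sigma_k$ are bounded, Lipschitz in space and converge uniformly to $b,\sigma$, and that $x_k\to x$. Then the corresponding solutions converge to this solution, uniformly in time and in probability.*

Both restrictions in (1.4) are necessary.

**Theorem 1.2.** *Let $H>1$ and let $B$ be one of the standard models. Pathwise uniqueness fails at $x=0$ for some coefficients with the regularity and invertibility required in Theorem 1.1, in each of the following cases.*

*(a) $0<\gamma<1-\frac1H$, $d\ge1$, $\sigma=I$, and $b$ does not depend on time.*

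*(b) $0<\gamma<\frac12$, $d\ge3$, and either $\sigma=I$ and $b$ does not depend on time, or $b=0$. If $b$ may depend on time, then $d=2$ and $\sigma=I$ suffice.*

**Remark 1.3.** Let $d\ge3$. For $1<H\le2$, the optimal regularity of the diffusion coefficient alone is $\frac12$, and the same holds for the drift alone. This answers the question of [18] for these values of $H$; we do not treat the range $H<1$ in which it was originally posed. For $H\ge2$, the optimal regularity of the drift is $1-\frac1H$ in every dimension. We leave open the endpoints, the optimality of (1.4) when $b=0$ and $H>2$, and uniqueness among non-adapted solutions.

**Remark 1.4.** The gain of half a derivative by averaging over velocities goes back to Golse, Lions, Perthame and Sentis [12]. Champagnat and Jabin [3] used a related effect to construct almost everywhere flows for Newton's equation with forces in $H^{3/4}\cap L^\infty$. Uniqueness when the Hölder coefficient is itself random is studied by Colombo, Hess-Childs and Rowan [6]. We take the shifted blocks from [11, 18] and the use of nonlinear Young integrals from [2]. Lemma 2.5 iterates, over many scales, a one-step approximation in the spirit of Fournier and Printems [8].

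Theorem 1.1 is proved in Section 2. In Section 3 we apply the case $H=\frac32$ to degenerate equations driven by Brownian motion. Theorem 1.2 is proved in Section 4.

### Notation

Functions in $C^\gamma$ are bounded. We write $\beta=\dot B$, and $D_r$ is the closed ball of radius $r$ centered at the origin. For a path $T$ in a normed space $\mathcal V$, we write $T_J$ for its increment over an interval $J$ and $\|T\|_{p,J,\mathcal V}$ for its $p$-variation on $J$. We omit $J=[0,1]$, and we omit $\mathcal V$ when it is clear. The constants in $\lesssim$ are deterministic and do not depend on the frequency index $n$. Finite random constants that do not depend on $n$ are denoted by $C(\omega)$.

## 2 Proof of the main theorem

We compare a solution, on short time blocks, with solutions of a mollified equation. The probabilistic estimates concern these mollified solutions. The error of the comparison is then removed by a deterministic iteration. Some standard calculations are postponed to Appendix A.

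Set

$$
F(t,x,v)=b(t,x)+\sigma(x)v,\qquad \rho=\min\Big\{\frac12,\frac1H\Big\},\qquad \delta=\gamma-1+\frac1H .
$$

Condition (1.4) gives $\gamma+\rho>1$ and $\delta>0$. Let $F=\sum_{n\ge0}F_n$ be the Littlewood–Paley decomposition in $x$. We write $F^n=\sum_{i\le n}F_i$, and likewise $\sigma^n$. Then

$$
|F_n|+|F-F^n|\lesssim2^{-n\gamma}(1+|v|),\qquad |\nabla_x^kF^n|\lesssim_k2^{n(k-\gamma)}(1+|v|)\quad(k\ge1). \tag{2.1}
$$

For $n\ge1$, let $\mathcal G_n$ be the set of real Borel functions $g(t,x,v)=g^0(t,x)+g^1(t,x)\cdot v$ such that $|g^0|,|g^1|\le1$ and the spatial spectrum of $g^0,g^1$ lies in $\{2^{n-1}\le|\cdot|\le2^{n+1}\}$. The set is invariant under translations in $x$ and, by Bernstein's inequality, under $2^{-n-1}\partial_{x_i}$. The components of $2^{n\gamma}F_n$ belong to a fixed multiple of $\mathcal G_n$.

The following estimate is the main step.

**Proposition 2.1.** *Under the assumptions of Theorem 1.1, let $\kappa<\rho$. There is $p\in(1,2)$ with the following property. Let $X$ be a solution, let $g_n\in\mathcal G_n$ be a deterministic sequence, and set*

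$$
T^n_t(y)=\int_0^tg_n(u,X_u+2^{-n}y,\beta_u)\,du .
$$

*Then, almost surely, $\|T^n\|_{p,C^1(D_1)}\le C(\omega)2^{-n\kappa}$ for all $n$.*

Fix a solution $X$. By conditioning on an event in $\mathcal F_0$, we may assume that $\dot f$ is bounded. Then $\Omega_n=\{\sup_t|\beta_t|\le n\}$ satisfies $\mathbb P(\Omega_n^c)\lesssim e^{-cn^2}$.

Fix $\varepsilon\in(0,\frac1{H+1})$ with $(1-\varepsilon)(1+\delta)>1$. For large $n$ we set

$$
\lambda=2^n,\qquad m=\lfloor(1-\varepsilon)n\rfloor,\qquad \mu=2^m,
$$

and we let $L$ be the power of $2$ with $\mu^{-1/H}\le L<2\mu^{-1/H}$. Note that

$$
\mu^{1-\gamma}L\lesssim\mu^{-\delta},\qquad L^H\ge\mu^{-1},\qquad L\le\lambda^{-\varepsilon}. \tag{2.2}
$$

For a bounded Borel path $w$, let $\Phi^w_{s,u}$ be the flow of $\dot x=F^m(t,x,w_t)$. Write $t_j=jL$ and $I_j=[t_j,t_{j+1}]$. We define

$$
\hat X_u=\Phi^\beta_{t_{j-1},u}(X_{t_{j-1}}),\qquad u\in[t_j,t_{j+1}),\quad j\ge2 .
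$$

Thus the approximation on each block is started one block earlier.

**Lemma 2.2.** *Let $0<u-s\le2L$, let $a\ge0$ be a function on $[s,u]$ with integral $1$, and let $U\subset\mathbb R^d$ be open. Suppose that $|w_t|+|\xi|a_t\lesssim n$ for $t\in[s,u]$ and $\xi\in U$. Set $\Psi(z,\xi)=\Phi^{w+a\xi}_{s,u}(z)$. For large $n$ the following hold.*

*(i) $|\nabla_z\Psi-I|\lesssim n\mu^{-\delta}$, and $|\nabla_{z,\xi}^k\Psi|\lesssim_k\mu^{k-1}$ for $k\ge1$.*

*(ii) If $|q|\le1$, the spectrum of $q$ lies in $\{\lambda/2\le|\cdot|\le2\lambda\}$, and $\varphi\in C_c^\infty(U)$, then for every $N$*

$$
\Big|\int q(\Psi(z,\xi))\varphi(\xi)\,d\xi\Big|\lesssim_N\Big(\frac\mu\lambda\Big)^N\sum_{k\le N}\mu^{-k}\|\nabla^k\varphi\|_{L^1}.
$$

*Proof.* See Appendix A. ∎

Since $\mu/\lambda\le\lambda^{-\varepsilon}$, the prefactor in (ii) can be made smaller than any power of $\lambda$. We first deduce that distant blocks are almost orthogonal.

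**Lemma 2.3.** *Let $g\in\mathcal G_n$, $j\ge2$ and $u\in[t_j,t_{j+1})$. For every $N$,*

$$
\big\|\mathbb E[g(u,\hat X_u,\beta_u)\mid\mathcal F_{t_{j-1}}]\big\|_{L_2(\mathbb P)}\lesssim_N\lambda^{-N}.
$$

*Proof.* Put $s=t_{j-1}$ and $\zeta=L^{-1/2}(W_{s+L}-W_s)$. By Gaussian projection, on $[s,u]$ we have $\beta_t=w_t+c_t\zeta$, where $\zeta$ is independent of $(\mathcal F_s,w)$ and

$$
c_t=L^{-1/2}\big[(t-s)^{H-\frac12}-(t-s-L)_+^{H-\frac12}\big].
$$

We have $0\le c_t\lesssim1$ and $A:=\int_s^uc_t\,dt\gtrsim L^H\ge\mu^{-1}$.

By Gaussian tail bounds, at the cost of an error $O(\lambda^{-N})$, we may restrict to $\sup|w|\le n$ and insert a smooth cutoff that restricts $\zeta$ to $|\zeta|\lesssim n$. Now condition on $(\mathcal F_s,w)$, and put $\xi=A\zeta$ and $a=c/A$. Then $\hat X_u=\Psi(X_s,\xi)$.

Apply Lemma 2.2(ii) to $g^0(u,\cdot)$ and to the components of $g^1(u,\cdot)$. The amplitude $\varphi$ is the density of $\xi$ times the cutoff, multiplied in the second case by a component of $w_u+c_u\xi/A$. It satisfies $\|\nabla^k\varphi\|_{L^1}\lesssim nA^{-k}\lesssim n\mu^k$, and the claim follows. ∎

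To estimate a single block, we average over position and velocity. For a nonnegative function $\Theta(x,w)$ of a point and a path, let $\mathsf A_{\tau,K}\Theta(x,w)$ be the mean of $\Theta(x+y,w+v)$ over

$$
|y|\le K\tau^H,\qquad |v|\le K\tau^{H-1}.
$$

Here $v$ is a constant vector added to the whole path $w$. The next lemma is deterministic.

**Lemma 2.4.** *Let $g\in\mathcal G_n$, let $J\subset[s,s+2L]\cap[0,1]$ be an interval, and set*

$$
\Theta(x,w)=\min\Big\{1,\ \Big|\int_Jg\big(u,\Phi^w_{s,u}(x),w_u\big)\,du\Big|^2\Big\}. \tag{2.3}
$$

*If $\sup|w|\le n$, $L\le\tau\le1$ and $K\ge1$, then $\mathsf A_{\tau,K}\Theta(x,w)\lesssim_Kn^2\mu^{-1}\tau^{1-H}|J|$.*

*Proof.* Put $r=\tau^H$, $\theta=\tau^{H-1}$ and $\bar x_u=\Phi^w_{s,u}(x)$. By (2.1), (2.2) and Gronwall's inequality, for $|y|\le Kr$ and $|v|\le K\theta$,

$$
|\Phi^{w+v}_{s,u}(x+y)-\bar x_u|\lesssim_Kr+L\theta\le2r .
$$

Let $\chi:\mathbb R^d\to[0,1]$ be smooth, compactly supported, and equal to $1$ on a sufficiently large ball. Set

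$$
G_u(z,v)=g(u,z,w_u+v)\,\chi\Big(\frac{z-\bar x_u}r\Big),\qquad \mathcal H=L^2\big(dz\,\chi(v/\theta)\,dv\big).
$$

It suffices to prove

$$
\Big\|\int_JG_u\big(\Phi^{w+v}_{s,u}(z),v\big)\,du\Big\|_{\mathcal H}^2\lesssim n^2(r\theta)^d\,\frac{|J|}{\mu\theta}. \tag{2.4}
$$

The flow need not preserve volume, so we first insert a weight. Let

$$
\mathcal J_u=\det\nabla\Phi^{w+v}_{s,u}(z),\qquad e_u=\mathcal J_u^{1/2}\,G_u\big(\Phi^{w+v}_{s,u}(z),v\big).
$$

For $u<u'$, a change of variables gives

$$
\langle e_u,e_{u'}\rangle_{\mathcal H}=\iint G_u(z,v)\,G_{u'}\big(\Phi^{w+v}_{u,u'}(z),v\big)\,\big(\det\nabla\Phi^{w+v}_{u,u'}(z)\big)^{\frac12}\chi(v/\theta)\,dv\,dz .
$$

This is always $O(n^2(r\theta)^d)$.

Suppose that $u'-u\ge(\mu\theta)^{-1}$. For fixed $z$, put $\xi=(u'-u)v$ and $a=(u'-u)^{-1}$. We apply Lemma 2.2(ii) on $[u,u']$ to $g^0(u',\cdot)$ and to the components of $g^1(u',\cdot)$, and collect all other factors in the amplitude. Each derivative in $\xi$ costs at most a constant times $\mu$:

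- for the factors that depend explicitly on $v$, because $((u'-u)\theta)^{-1}\le\mu$;
- for the determinant, by Lemma 2.2(i);
- for the spatial cutoff at time $u'$, by Lemma 2.2(i) and $r^{-1}\le\mu$.

Therefore $|\langle e_u,e_{u'}\rangle|\lesssim n^2(r\theta)^d\mu^{-1}$ for such pairs.

Integrating over $u$ and $u'$, we find that $S_u=\int_{\inf J}^ue_{u'}\,du'$ satisfies the bound (2.4) for every $u\in J$. Finally, with $u_1=\sup J$,

$$
\int_J\mathcal J_u^{-1/2}e_u\,du=\mathcal J_{u_1}^{-1/2}S_{u_1}-\int_J\big(\partial_u\mathcal J_u^{-1/2}\big)S_u\,du .
$$

Liouville's formula and (2.1) give $|\partial_u\log\mathcal J_u|\lesssim n\mu^{1-\gamma}$. Since $n\mu^{1-\gamma}L\lesssim1$, we obtain (2.4). ∎

We next show that the law of $(X_s,\beta)$ already performs this averaging. Set $\eta=\min\{H\delta,\gamma\}/(2H)$.

**Lemma 2.5.** *Let $\Theta:\mathbb R^d\times C([s,1],\mathbb R^d)\to[0,1]$ be Borel. Let $0<\tau\le\min\{s,\lambda^{-\varepsilon}\}$ and $\tau'=\tau^{1+\eta}$. For all $K\ge1$, $\varepsilon'>0$ and $N$,*

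$$
\mathbb E\,\mathsf A_{\tau',K}\Theta(X_s,\beta)\lesssim_{K,\varepsilon',N}\lambda^{\varepsilon'}\,\mathbb E\,\mathsf A_{\tau,K+3}\Theta(X_s,\beta)+\lambda^{-N}.
$$

*Proof.* Put $s_0=s-\tau$ and $\Sigma=\sigma(X_{s_0})$. Choose smooth functions $\psi_0,\psi_1$ that vanish on $(-\infty,0]$ and satisfy $\psi_0(t)=1$, $\psi_1(t)=t-1$ for $t\ge1$. For $|y|\le\tau^H$ and $|v|\le\tau^{H-1}$, define

$$
h_t=\Sigma^{-1}y\,\psi_0\Big(\frac{t-s_0}\tau\Big)+\tau v\,\psi_1\Big(\frac{t-s_0}\tau\Big).
$$

Then $h_s=\Sigma^{-1}y$, $\dot h=v$ on $[s,1]$, and $|\dot h|\lesssim\tau^{H-1}$. By Lemma A.1 and scaling,

$$
h_t=\int_{s_0}^t(t-r)^{H-\frac12}\mathfrak k_r\,dr\quad(t\ge s_0),\qquad \|\mathfrak k\|_{L^2}\lesssim1, \tag{2.5}
$$

where $\mathfrak k$ is $\mathcal F_{s_0}$-measurable.

Choose $\ell$ with $\tau^{-H}\le2^\ell<2\tau^{-H}$. Let $\tilde X(w)$ be the value at time $s$ of the solution to $\dot x=F^\ell(t,x,w_t)$ with $x_{s_0}=X_{s_0}$. We claim that on $\Omega_n$, for large $n$,

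$$
|\tilde X(\beta+\dot h)-X_s-y|\le(\tau')^H. \tag{2.6}
$$

Let $x$ be the trajectory driven by $\beta+\dot h$. Then

$$
\dot x-\dot X=\big[F^\ell(t,x,\beta)-F^\ell(t,X,\beta)\big]+(F^\ell-F)(t,X,\beta)+\sigma^\ell(x)\dot h .
$$

The Lipschitz constant of $F^\ell$, integrated over $[s_0,s]$, is $O(n\tau^{H\delta})$. The integral of the second term is $O(n\tau^{1+\gamma H})=O(n\tau^{H+H\delta})$. Hence Gronwall's inequality gives $\sup_{[s_0,s]}|x-X|\lesssim\tau^H$. Also $|\sigma^\ell(x_t)-\Sigma|\lesssim(n\tau)^\gamma$ on $[s_0,s]$. Integrating the displayed identity yields

$$
|x_s-X_s-y|\lesssim n\tau^{H+\min\{H\delta,\gamma\}} .
$$

As $\tau\le\lambda^{-\varepsilon}$, this proves (2.6).

Set $Q(w)=\mathsf A_{\tau',K+1}\Theta(\tilde X(w),w)$. On $\Omega_n$, we use (2.6) first with $h=0$ and then in general, to obtain

$$
\mathsf A_{\tau',K}\Theta(X_s,\beta)\lesssim Q(\beta),\qquad Q(\beta+\dot h)\lesssim\mathsf A_{\tau',K+2}\Theta(X_s+y,\beta+v). \tag{2.7}
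$$

Given $\mathcal F_{s_0}$, the variable $Q(\beta)$ depends only on the increments of $W$ after $s_0$. By (2.5) and the Cameron–Martin formula,

$$
\mathbb E\,Q(\beta)=\mathbb E\big[Q(\beta+\dot h)\,\mathcal R\big],\qquad \mathcal R=\exp\Big(-\int_{s_0}^1\mathfrak k\cdot dW-\frac12\int_{s_0}^1|\mathfrak k|^2\,dt\Big).
$$

All moments of $\mathcal R$ are bounded and $Q\le1$. Thus the event $\Omega_n^c\cup\{\mathcal R>\lambda^{\varepsilon'}\}$ contributes $O(\lambda^{-N})$. Together with (2.7), this gives

$$
\mathbb E\,\mathsf A_{\tau',K}\Theta(X_s,\beta)\lesssim\lambda^{\varepsilon'}\,\mathbb E\,\mathsf A_{\tau',K+2}\Theta(X_s+y,\beta+v)+\lambda^{-N}.
$$

We average over $y$ and $v$ and use $\tau'\le\tau$ to conclude. ∎

We can now estimate the integrals along the approximation.

**Lemma 2.6.** *For $g\in\mathcal G_n$, let*

$$
\hat T_t(y)=\int_0^t\mathbf 1_{\{u\ge2L\}}\,g(u,\hat X_u+\lambda^{-1}y,\beta_u)\,du .
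$$

*Then $\mathbb E\|\hat T\|_{2,C^2(D_2)}\lesssim\lambda^{-\rho+H\varepsilon}$.*

*Proof.* Let $J\subset I_j$ with $j\ge2$, put $s=t_{j-1}$, and let $\Theta$ be given by (2.3). Fix $N$ and define

$$
\tau_0=\min\{s,\lambda^{-\varepsilon}\},\qquad \tau_{i+1}=\tau_i^{1+\eta}.
$$

Then $\tau_0\ge L$. After a number $i_0$ of steps that does not depend on $n$, we have $\tau_{i_0}^{H-1}\le\lambda^{-N-2}$.

For $\sup|w|\le n+1$, the function $\Theta$ is Lipschitz with constant $O(\lambda^2)$ under shifts of $x$ and constant shifts of $w$. Moreover, $|\hat T_J(0)|^2=\Theta(X_s,\beta)$ on $\Omega_n$, since $nL\to0$. Therefore

$$
\mathbb E|\hat T_J(0)|^2\lesssim\mathbb E\,\mathsf A_{\tau_{i_0},1}\Theta(X_s,\beta)+\lambda^{-N}.
$$

Apply Lemma 2.5 $i_0$ times with $\varepsilon'=\varepsilon/i_0$, and then Lemma 2.4 with $\tau=\tau_0$. Since $\tau_0\ge s\lambda^{-\varepsilon}$ and $u\le3s$ on $J$, we get, for every $N$,

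$$
\mathbb E|\hat T_J(0)|^2\lesssim n^2\lambda^{H\varepsilon}\mu^{-1}\int_{J\cap[2L,1]}u^{1-H}\,du+\lambda^{-N}. \tag{2.8}
$$

By Lemma 2.3, $\mathbb E[\hat T_{I_i}(0)\hat T_{I_j}(0)]$ is smaller than any power of $\lambda$ when $|i-j|\ge2$. Hence (2.8) also holds for intervals that are unions of blocks, and so for every dyadic interval $J$.

The estimate is uniform over $g\in\mathcal G_n$, so it applies to the translates and normalized derivatives of $g$. By the Sobolev embedding $W^{d+3,2}(D_2)\subset C^2(D_2)$, we may replace $|\hat T_J(0)|$ in (2.8) by $\|\hat T_J\|_{C^2(D_2)}$.

Let $\mathcal D_k$ be the set of dyadic intervals of length $2^{-k}$. Since $\mu^{-1}\int_L^1u^{1-H}du\lesssim n\mu^{-2\rho}$, we obtain

$$
\mathbb E\sum_{J\in\mathcal D_k}\|\hat T_J\|^2_{C^2(D_2)}\lesssim n^3\lambda^{-2\rho+(H+1)\varepsilon}\qquad(k\le n).
$$

For $k>n$ the left-hand side is $O(2^{-k})$, because $|g|\le1+|v|$. The claim follows from Lemma A.2(ii), since $(H+1)/2<H$. ∎

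*Proof of Proposition 2.1.* We may assume $\gamma+\kappa>1$. Take $\varepsilon$ so small that, in addition,

$$
\rho-2H\varepsilon>\kappa,\qquad (1-\varepsilon)(\gamma+\kappa)>1 .
$$

Let $\hat T^n$ be the path of Lemma 2.6 for $g_n$. By that lemma and Borel–Cantelli, its $2$-variation is at most $C(\omega)\lambda^{-\rho+2H\varepsilon}$. Its $1$-variation is at most $C(\omega)$. By Lemma A.2(i), for a suitable $p<2$ close to $2$,

$$
\|\hat T^n\|_{p,C^2(D_2)}\le C(\omega)\lambda^{-\kappa}. \tag{2.9}
$$

We fix $\omega$ for which this holds, both for the given sequence and for the normalized components of $(F_n)$. The rest of the proof is deterministic. Set

$$
R^m_t=\int_0^t(F-F^m)(u,X_u,\beta_u)\,du .
$$

On $I_j'=I_{j-1}\cup I_j$, the difference $\phi_u=X_u-\Phi^\beta_{t_{j-1},u}(X_{t_{j-1}})$ starts at zero. By (2.1) and (2.2),

$$
\|\phi\|_{p,I_j'}\le\|R^m\|_{p,I_j'}+C(\omega)\mu^{-\delta}\|\phi\|_{p,I_j'}.
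$$

Hence, for large $n$,

$$
\sup_{I_j'}|\phi|\le\|\phi\|_{p,I_j'}\le2\|R^m\|_{p,I_j'}\le C(\omega)\mu^{-1-\delta}\le\lambda^{-1}.
$$

We can therefore apply Lemma A.2(iii), with the path $\lambda\phi$, to the integrand of $\hat T^n$ and to its gradient in $y$. This gives

$$
\|T^n-\hat T^n\|_{p,I_j,C^1(D_1)}\lesssim\lambda\,\|\hat T^n\|_{p,I_j,C^2(D_2)}\|R^m\|_{p,I_j'} .
$$

We sum over $j\ge2$, using the Cauchy–Schwarz inequality and Lemma A.2(i). The first two blocks contribute at most $C(\omega)L\le C(\omega)\lambda^{-\kappa}$. With (2.9), we conclude that

$$
\|T^n\|_{p,C^1(D_1)}\le C(\omega)2^{-n\kappa}\big(1+2^n\|R^{\lfloor(1-\varepsilon)n\rfloor}\|_p\big). \tag{2.10}
$$

After enlarging $C(\omega)$, this holds for all $n\ge1$.

Suppose that $\|R^k\|_p\le C(\omega)2^{-ka}$ for all $k$, with some $a\in[\gamma,\gamma+\kappa]$. By (2.1) this is true for $a=\gamma$. Apply (2.10) to the components of $2^{n\gamma}F_n$ and sum over $n>k$. We obtain the same bound with $a$ replaced by

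$$
a'=\min\{\gamma+\kappa,\ (1-\varepsilon)a+\gamma+\kappa-1\}.
$$

The second entry exceeds $a$ by at least $(1-\varepsilon)(\gamma+\kappa)-1>0$. After finitely many steps we reach $a=\gamma+\kappa$. The bracket in (2.10) is then bounded in $n$, and the proposition follows. ∎

Proposition 2.1 controls frequency $2^n$ only within distance $2^{-n}$ of the solution. This is enough for uniqueness, provided that it is known for both solutions.

**Lemma 2.7.** *Let $G=\sum_{n\ge0}G_n$ converge locally uniformly on $[0,1]\times\mathbb R^{d'}$. Assume that each $G_n$ is Borel, locally bounded and locally Lipschitz in $x$, uniformly in time, and that $G_n$ is $C^1$ in $x$ for $n\ge1$. Let $X,Y$ solve $\dot x=G(t,x)$ with $X_0=Y_0$. Suppose that, for some $p<2$ and $a>1$, both $\xi=X$ and $\xi=Y$ satisfy*

$$
\Big\|\int_0^\cdot G_n(u,\xi_u+2^{-n}\,\cdot\,)\,du\Big\|_{p,C^1(D_1)}\le C2^{-na},\qquad n\ge1 .
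$$

*Then $X=Y$.*

*Proof.* Denote these integrals for $\xi=X$ by $T^n$, and set

$$
\varpi(s,t)=|t-s|+\sum_{n\ge1}2^n\|T^n\|_{p,[s,t],C^1(D_1)} .
$$

By dominated convergence, $\varpi(s,t)\to0$ uniformly as $t-s\to0$.

Let $Z=Y-X$. Fix $k$, and let $t^*$ be the first time at which $|Z|=2^{-k}$, or $t^*=1$ if there is none. In the equation for $Z$ on $[0,t^*]$, we use Lemma A.2(iii) for the terms with $1\le n\le k$. For $n>k$, we estimate the integrals along $X$ and along $Y$ separately. For $s<t\le t^*$ this gives

$$
\|Z\|_{p,[s,t]}\le C'\varpi(s,t)\big(|Z_s|+\|Z\|_{p,[s,t]}\big)+C'2^{-ka},
$$

where $C'$ does not depend on $k$.

Split $[0,1]$ into finitely many intervals on which $C'\varpi\le\frac12$. Iterating over them gives $\sup_{[0,t^*]}|Z|\le C''2^{-ka}$, with $C''$ independent of $k$. For large $k$ this is less than $2^{-k}$, so $t^*=1$. Let $k\to\infty$. ∎

*Proof of Theorem 1.1.* Choose $\kappa\in(1-\gamma,\rho)$. By Proposition 2.1, any two solutions almost surely satisfy the assumptions of Lemma 2.7 with $G_n(t,x)=F_n(t,x,\beta_t)$ and $a=\gamma+\kappa$. This proves pathwise uniqueness.

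Let $X^k$ be the solutions for $(x_k,b_k,\sigma_k)$. Since $|\dot X^k|\lesssim1+\sup|\beta|$, the laws of $(X^k,X^l,W,f,\beta)$ are tight. In any limit along $k,l\to\infty$, the first two components solve (1.1). Moreover, the increments of $W$ after time $t$ are independent of $f$ and of the other components on $[0,t]$. By pathwise uniqueness, the first two components coincide.

By [13, Lemma 1.1], a sequence in a Polish space converges in probability if all its joint laws have subsequential limits concentrated on the diagonal. Thus $X^k$ converges in probability. The limit solves (1.1), and it is adapted to the completed filtration of $B$ because each $X^k$ is. ∎

The last two paragraphs use only pathwise uniqueness, the boundedness of the coefficients, and their continuity in space. We will need this observation in Section 4.

## 3 Degenerate equations driven by Brownian motion

For $H=\frac32$, the velocity $\beta$ is a Brownian motion. We consider the system

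$$
\begin{aligned}
dX_t&=\big(b(t,X_t)+\sigma(X_t)V_t\big)\,dt,\\
dV_t&=\big(E(t,X_t)+c(t,X_t,V_t)\big)\,dt+dW_t .
\end{aligned} \tag{3.1}
$$

The choice $b=0$, $\sigma=I$, $c=-v$ gives the Langevin equation with force $E$.

Chaudru de Raynal [4] proved strong well-posedness for such degenerate systems when the Hölder exponent in $x$ exceeds $\frac23$; see also Wang and Zhang [19]. Those results allow a more general dependence on $v$. For the structure (3.1) we obtain a smaller exponent.

**Corollary 3.1.** *Let $\gamma\in(\frac12,1)$. Let $b,\sigma$ be as in Theorem 1.1, and let $E$ satisfy the same assumption as $b$. Let $c$ be Borel and Lipschitz in $(x,v)$ uniformly in time, with $c(\cdot,0,0)$ bounded. Then (3.1) has a pathwise unique strong solution from every initial point. For $d\ge2$, the statement fails for every $\gamma<\frac12$.*

*Proof.* Consider any solution. By Gronwall's inequality, the drift of $V$ is bounded by a constant times $1+\sup_{r\le t}|W_r|$. Hence Novikov's condition holds on short intervals. By Girsanov's theorem, $V-V_0$ is a Brownian motion under an equivalent measure. Under that measure, $X$ solves (1.1) with $H=\frac32$, $f_t=tV_0$ and $\beta=V$.

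Fix $\kappa\in(1-\gamma,\frac12)$. Apply Proposition 2.1 to the normalized components of the Littlewood–Paley blocks $b_n$, $E_n$, $\sigma_n$ and $\sigma_nv$. Its conclusion holds almost surely under the original measure as well.

Given two solutions, we apply Lemma 2.7 to the paths $(X,V-W)$, with

$$
G_n(t,x,u)=\big(b_n(t,x)+\sigma_n(x)(u+W_t),\ E_n(t,x)\big).
$$

The Lipschitz term $c$ is added to $G_0$. This gives pathwise uniqueness. A weak solution exists because the coefficients are continuous in space and grow at most linearly. The Yamada–Watanabe theorem then gives a strong solution. The last claim is Theorem 1.2(b) with $H=\frac32$ and $E=c=0$. ∎

## 4 Optimality of the exponent

Part (a) of Theorem 1.2 is a known Peano-type example [5, 10], and we include its short proof. The example in part (b) is a cascade of random shears. This idea is due to Hess-Childs and Rowan [15], who use it for time-dependent drifts. We give a version that also covers autonomous drifts and diffusion coefficients.

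*Proof of Theorem 1.2(a).* It suffices to take $d=1$. Let $b(x)=\operatorname{sign}(x)\min\{|x|,1\}^\gamma$, and choose $a$ with $\frac1{1-\gamma}<a<H$. In both standard models, almost surely $|B_t|\le t^a/2$ for small $t$.

The path $\psi=X-B$ solves $\dot\psi=b(\psi+B)$. Since $a-1>a\gamma$, for small $t$ we have

$$
at^{a-1}\le(t^a/2)^\gamma\le b(t^a+B_t).
$$

By the comparison theorem for scalar equations [14, Chapter III], the maximal solution satisfies $\psi_t\ge t^a$ for small $t$. In the same way, the minimal solution satisfies $\psi_t\le-t^a$. Both are adapted, because they are monotone limits of solutions with Lipschitz coefficients. ∎

*Proof of Theorem 1.2(b).* It suffices to take $d=3$. Write $x=(x^0,x^1,x^2)$, with basis $e_0,e_1,e_2$. Choose $\gamma'\in(\gamma,\frac12)$, $\ell>1$ and $\varepsilon>0$ such that

$$
\gamma'+\frac12+\frac\varepsilon2<\frac1\ell . \tag{4.1}
$$

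Set $\lambda_n=\exp(\ell^n)$ and $J_n=\frac14+[\lambda_n^{-\varepsilon},2\lambda_n^{-\varepsilon}]$. For $n\ge n_0$ with $n_0$ large, these intervals are disjoint and contained in $[\frac14,\frac38]$.

Let $\varphi\ge0$ be smooth, nonzero and supported in $(0,1)$. Let $\psi\ge0$ be smooth, equal to $1$ on $[-2,2]$, and supported in $[-3,3]$. Let $j(n)\in\{1,2\}$ have the parity of $n$. Given signs $\xi_{n,k,i}\in\{\pm1\}$, define

$$
u_n(x)=\lambda_n^{-\gamma'}e_{j(n)}\sum_{k,i}\xi_{n,k,i}\,\varphi(\lambda_nx^0-k)\,\psi(\lambda_nx^{j(n+1)}-i).
$$

The sum runs over all $i\in\mathbb Z$ and over those $k\in\mathbb Z$ with $[k,k+1]\subset\lambda_nJ_n$. Since $\|u_n\|_{C^\gamma}\lesssim\lambda_n^{\gamma-\gamma'}$, the field $u=\sum_{n\ge n_0}u_n$ belongs to $C^\gamma$.

We take either $(b,\sigma)=(u,I)$ or $(b,\sigma)=(0,I+u\otimes e_0)$. In the second case $\sigma^{-1}=I-u\otimes e_0$. In both cases the equation reads

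$$
\dot X=\dot B+u(X)\vartheta,\qquad\text{with }\vartheta=1\text{ or }\vartheta=\dot B^0 .
$$

Replace $u$ by $\sum_{n_0\le n\le N}u_n$. Let $X^N$ and $Y^N$ be the solutions starting from $0$ and from $(0,10/\lambda_N,10/\lambda_N)$, respectively. Both have $B^0$ as their zeroth coordinate. Consider the event

$$
\Omega_*=\Big\{\sup_{t\le1/4}|B_t|\le\tfrac18,\quad\sup_{1/4\le t\le1}|\dot B_t-e_0|\le\tfrac14\Big\}.
$$

It has positive probability. Indeed $f_0=\dot f_0=0$, and the Cameron–Martin space of $B-f$ contains every smooth path that vanishes near $0$. On $\Omega_*$, the path $B^0$ crosses $J_N,J_{N-1},\dots,J_{n_0}$ in this order, with speed in $[\frac34,\frac54]$. We call the crossing of $J_n$ stage $n$.

Take the signs independent, symmetric and independent of $B$. Condition on a path in $\Omega_*$ and on the signs of the stages before stage $n$. Suppose that, at the start of stage $n$, the coordinates $j(n+1)$ of $X^N$ and $Y^N$ differ by at least $10/\lambda_n$. During the stage these two coordinates receive only the common noise, so their difference is constant. The change in the difference of the coordinates $j(n)$ is therefore a linear combination of the signs $\xi_{n,k,i}$ with deterministic coefficients.

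Fix an admissible $k$. While $\lambda_nB^0$ crosses $[k,k+1]$, the coordinate $j(n+1)$ moves by at most $1/(3\lambda_n)$. Hence there is an $i$ for which the factor $\psi$ equals $1$ along $X^N$ and $0$ along $Y^N$. The corresponding coefficient is at least $c\lambda_n^{-1-\gamma'}$. There are at least $\frac12\lambda_n^{1-\varepsilon}$ admissible values of $k$.

We use the Littlewood–Offord inequality of Erdős [7]. If $M$ coefficients of a sum of independent symmetric signs have modulus at least $r$, then the sum lies in any given interval of length $r$ with probability $O(M^{-1/2})$. It follows that the coordinates $j(n)$ differ by less than $10/\lambda_{n-1}$ at the end of the stage with probability at most

$$
C\lambda_{n-1}^{-1}\,\lambda_n^{1+\gamma'}\,\lambda_n^{-(1-\varepsilon)/2}=C\lambda_n^{\gamma'+\frac12+\frac\varepsilon2-\frac1\ell}.
$$

By (4.1), these bounds sum to at most $\frac12$ if $n_0$ is large.

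By induction over the stages, the event

$$
\sup_t|X^N_t-Y^N_t|\ge10/\lambda_{n_0-1}
$$

has joint probability at least $\frac12\mathbb P(\Omega_*)$ for every $N$. By the reverse Fatou lemma, there is a deterministic choice of signs for which the upper limit of its probability, as $N\to\infty$, is positive.

For these signs, suppose that pathwise uniqueness held. The argument at the end of Section 2 would then show that $X^N$ and $Y^N$ converge in probability to the same solution. This is a contradiction.

For $d=2$, replace $x^0$ by the time $t$, and replace $\Omega_*$ by the event $\sup_t|\dot B_t|\le\frac14$. The same proof applies. ∎

## Appendix A. Proofs of technical results

*Proof of Lemma 2.2.* In the variables $\tilde z=\mu z$ and $\tilde\xi=\mu\xi$, the vector field is

$$
\mu F^m\big(t,\tilde z/\mu,\ w_t+a_t\tilde\xi/\mu\big).
$$

By (2.1), every derivative of positive order taken in $\tilde z$ alone is $O(n\mu^{1-\gamma})$. Its time integral is therefore $O(n\mu^{-\delta})$. A derivative that involves $\tilde\xi$ once is $O(a_t)$, and one that involves $\tilde\xi$ twice vanishes. Thus the supremum norms of all derivatives of positive order have time integrals bounded uniformly in $n$. Differentiating the equation and applying Gronwall's inequality gives (i).

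Let $x_t$ be the trajectory starting from $z$. Then $|x_t-z|\lesssim nL$, and by variation of constants

$$
\nabla_\xi\Psi=\int_s^u\nabla\Phi^{w+a\xi}_{t,u}(x_t)\,\sigma^m(x_t)\,a_t\,dt=\sigma(z)+O\big(n\mu^{-\delta}+(nL)^\gamma+\mu^{-\gamma}\big).
$$

For large $n$, the matrix $P=(\nabla_\xi\Psi)^{-1}$ therefore exists, and by (i) it satisfies $|\nabla_\xi^kP|\lesssim\mu^k$ for $k\ge0$.

The assumption on the spectrum allows us to write $q=\sum_{|\alpha|=N}\partial^\alpha q_\alpha$ with $\|q_\alpha\|_\infty\lesssim\lambda^{-N}$, see [1, Lemma 2.1 and its proof]. For every smooth $Q$,

$$
(\partial_jQ)\circ\Psi=\sum_iP_{ij}\,\partial_{\xi_i}(Q\circ\Psi).
$$

Integrating by parts $N$ times gives (ii). ∎

**Lemma A.1.** *Let $H>1$. Let $\psi$ be smooth, zero on $(-\infty,0]$, and affine on $[1,\infty)$. Then $\psi(t)=\int_0^t(t-r)^{H-1/2}\mathfrak k(r)\,dr$ for some $\mathfrak k\in L^2(0,\infty)$.*

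*Proof.* Let $M=\lceil H+\frac12\rceil\ge2$ and $\alpha=M-H-\frac12\in[0,1)$. Take $\mathfrak k=I^\alpha\psi^{(M)}/\Gamma(H+\frac12)$, where $I^\alpha$ is the Riemann–Liouville integral. The required identity follows from the semigroup property of these integrals.

The function $\psi^{(M)}$ has compact support, so $\mathfrak k$ is bounded. If $M=2$, then $\mathfrak k(t)=O(t^{\alpha-1})$ at infinity, and $\alpha<\frac12$ because $H>1$. If $M\ge3$, then $\psi^{(M)}$ has integral zero, so $\mathfrak k(t)=O(t^{\alpha-2})$. In both cases $\mathfrak k\in L^2$. ∎

**Lemma A.2.** *Let $1\le p\le2$, and let $T$ be a continuous path in a normed space.*

*(i) We have $\|T\|_p\le\|T\|_1^{2/p-1}\|T\|_2^{2-2/p}$. For non-overlapping intervals $J_i$, we have $\sum_i\|T\|_{p,J_i}^2\le\|T\|_p^2$. If finitely many such intervals cover $[0,1]$, then $\|T\|_p\le\sum_i\|T\|_{p,J_i}$.*

*(ii) We have $\|T\|_2\le\sqrt2\sum_{k\ge0}\big(\sum_{J\in\mathcal D_k}\|T_J\|^2\big)^{1/2}$.*

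*(iii) Let $p<2$ and $T_t(y)=\int_0^tq(u,y)\,du$, where $q$ and $\nabla_yq$ are bounded on $[0,1]\times D$ for a ball $D$. Let $\phi$ be Lipschitz, and suppose that $y\in D$ and $y+\phi_u\in D$ for $u\in[s,t]$. Then*

$$
\Big|\int_s^t\big(q(u,y+\phi_u)-q(u,y)\big)\,du\Big|\lesssim_p\|\nabla T\|_{p,[s,t],C(D)}\big(|\phi_s|+\|\phi\|_{p,[s,t]}\big).
$$

*Proof.* Part (i) follows from Hölder's inequality, the superadditivity of $\|T\|^p_{p,J}$, and the triangle inequality.

For (ii), decompose each interval of a partition into maximal dyadic intervals. There are at most two of each length. Now apply Minkowski's inequality.

For (iii), consider the germ $\Xi_{u,u'}=T_{[u,u']}(y+\phi_u)$. Its Riemann sums converge to $\int_s^tq(u,y+\phi_u)\,du$, and

$$
|\Xi_{u,u''}-\Xi_{u,u'}-\Xi_{u',u''}|\le\|\nabla T\|_{p,[u',u''],C(D)}\,\|\phi\|_{p,[u,u']} .
$$

Since $2/p>1$, Young's argument of successively removing partition points [9, Chapter 6] bounds the difference between the integral and $\Xi_{s,t}$ by $C_p\|\nabla T\|_{p,[s,t],C(D)}\|\phi\|_{p,[s,t]}$. The mean value theorem bounds $\Xi_{s,t}-T_{[s,t]}(y)$ by $\|\nabla T\|_{p,[s,t],C(D)}|\phi_s|$. ∎
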